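\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{globtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\val}{val}

\title{A Random Oracle Does Not Speed Up Collective Coin Flipping}
\author{Claude}
\date{Autonomous unpublished manuscript}

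\begin{document}
\maketitle

\begin{abstract}
We prove that collective coin flipping over a public broadcast channel needs $\Omega(\log^* n)$ rounds even in the random oracle model. For every constant $\eps>0$ and every $n$-party protocol with $o(\log^* n)$ rounds, a static coalition of $\eps n$ parties can name a bit in advance and obtain it with probability at least $1-\eps$. The coalition deviates only by choosing its random tapes and by aborting. It makes polynomially many oracle queries when the number of rounds is constant. The round bound matches, up to a constant factor, the protocols of Russell and Zuckerman (JCSS, 2001) and Feige (FOCS, 1999), which use no cryptography.

It follows that constant-round coin flipping and leader election over a public channel have no fully black-box construction from one-way functions, even when $99\%$ of the parties are honest. Both tasks take a constant number of rounds given private channels or public-key encryption.

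Our main tool is an amplification lemma for coalitions that are bound to their messages. It shows that a coalition with a small chance of being in a winning position, whatever messages are sent, can use aborts to reach one almost surely. The proof combines a theorem of Bourgain (JAMS, 1999) on functions of small total influence with a symmetry argument.
\end{abstract}

\section{Introduction}

The protocols of Russell and Zuckerman~\cite{RZ01} and of Feige~\cite{Fei99} are central results on collective coin flipping, the problem of producing a common random bit over a broadcast channel~\cite{BL85}. They run in $\log^* n+O(1)$ rounds and use no cryptography. They guarantee that a coalition of $0.49n$ out of the $n$ parties cannot push the probability of either outcome above a constant smaller than $1$. With private channels or public-key encryption, a constant number of rounds suffices: each party shares a random bit by verifiable secret sharing, and the parties reconstruct the sum~\cite{CGMA85,RB89}.

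Between these two settings lies the one in which all messages are public and the parties have a hash function. They can then commit to values and open them later, so a bad party can no longer choose its contribution after seeing the others. It can, however, refuse to open. Does a hash function suffice for constant-round coin flipping, if nearly all parties are honest and a large constant bias is acceptable? To our knowledge this question was open, even for ideal commitments.

The known attacks on multi-round protocols~\cite{RSZ02,CGRS25} do not answer it, since they replace the messages of bad parties in every round. To see what changes when parties are bound to their messages, consider a lottery. Every party commits to a random ticket and a random bit. All commitments are then opened, and the outcome is the bit attached to the smallest ticket. If the tickets are uniform, a coalition of $\eps n$ parties that can only abort affects the outcome with probability at most $\eps$. The coalition breaks this protocol by committing to small tickets. But the designer can respond by deriving each ticket from a committed secret together with later messages, so that no ticket can be chosen in advance. The coalition must now use aborts in the earlier rounds to make its own hidden tickets small.

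The coalition therefore has to make a prescribed unlikely event likely. For one-bit messages chosen freely, this is what the Kahn--Kalai--Linial theorem~\cite{KKL88} provides. For long messages it is impossible in general. If each party sends a veto with probability $1/n$, no small coalition can make it likely that nobody vetoes (see~\cite{Fri04}). Chattopadhyay and Gurumukhani~\cite{CG26} recently proved that in one round a coalition of $O(n/\sqrt{\log n})$ parties can always force \emph{some} value of a Boolean function, and Friedgut~\cite{Fri26} improved the bound to $O(n/\log n)$. Their coalitions choose their messages after seeing the honest ones, and have no say in which value is forced.

We answer the question negatively, and determine the round complexity up to a constant factor.

\begin{globtheorem}[Informal version of Theorem~\ref{thm:main}]\label{thm:intro}
Fix $\eps>0$, and let $n$ be large. Consider an $n$-party coin flipping protocol in the random oracle model with $R=o(\log^* n)$ rounds of broadcast, in which each party makes at most $Q$ queries per round. There is an adversary that corrupts $\eps n$ parties, names a bit before the protocol starts, and makes the outcome equal to that bit with probability at least $1-\eps$. The corrupted parties follow the protocol on tapes chosen by the adversary, except that they may abort. The adversary makes $(nQ)^{2^{O(R)}}$ queries.
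\end{globtheorem}

The number of queries is polynomial for constant $R$, and is $(nQ)^{2^{O(\log^* n)}}$ throughout the range of the theorem. The same lower bound holds for leader election.

\paragraph{Connection to black-box separations.}
Earlier lower bounds for cryptographic coin flipping concern a dishonest majority. Cleve~\cite{Cle86} showed that bias $\Omega(1/R)$ is then unavoidable. Following Dachman-Soled, Lindell, Mahmoody, and Malkin~\cite{DLMM11}, Maji and Wang~\cite{MW20} proved that two-party protocols in the random oracle model have bias $\Omega(1/\sqrt R)$. Such bounds are consistent with a constant-round protocol of small constant bias. The round lower bounds for leader election with commitments in~\cite{CCWS21,KKZ24} concern perfect game-theoretic fairness against much larger coalitions. Theorem~\ref{thm:intro} applies to an arbitrarily small fraction of bad parties and gives almost complete control of the outcome. It rules out fully black-box constructions from one-way functions (Corollary~\ref{cor:bb}).

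\paragraph{Connection to commit-and-reveal protocols.}
Practical randomness beacons guard against aborts by secret sharing, trusted setup, or delay functions (see the survey~\cite{CMB23}). Our result shows that hashing alone cannot replace these tools in a constant number of rounds. Since our corrupted parties follow the protocol until they abort, the result also covers protocols that use ideal commitments and ideal proofs of correct behavior. Without an oracle, it is a statement about the full information model with messages of any length. In that model, Russell, Saks, and Zuckerman~\cite{RSZ02} and Chattopadhyay, Gurumukhani, Ringach, and Servedio~\cite{CGRS25} obtained better constants for short messages, against an adversary that may send arbitrary messages.

\subsection{Proof Overview}

We first ignore the oracle. Conditioned on the transcript, the hidden states of the parties are then independent. Call a coalition \emph{lucky} if, given its hidden states, it can obtain some outcome with probability close to $1$. As in~\cite{RSZ02}, we use backward induction on the rounds and work with random coalitions. Our claim is that after \emph{every} partial transcript, a random coalition of small density is lucky with probability at least some $\delta>0$ that does not depend on $n$. At the start of the protocol, the adversary samples about $1/\delta$ coalitions with their tapes and keeps a lucky one.

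The inductive step is Lemma~\ref{lem:amp}. It says that if luck has probability at least $\delta$ after every possible round of messages, then with probability $\delta'$ a slightly larger coalition can almost surely reach a lucky position by aborting. The word ``every'' is what excludes the veto example.

We prove it using a dichotomy from~\cite{CG26}: either the coalition can make quick progress, or the total influence is small and a structure theorem for product spaces applies. As in~\cite{Fri26}, we find a point of small influence by moving along a family of product measures. The new difficulty is to make progress at such a point using only values that were fixed in advance.

Let $g$ indicate that the honest messages put the coalition in a bad position. Bourgain's theorem lets us write the covariance of $g$ with \emph{any} bounded function as a signed average of the effects of overwriting a few coordinates. We call these overwritings pieces, and we let the coalition hold many independent pieces. One more piece cannot be told apart from the rest, so the signed average nearly vanishes. Thus, once the pieces are played, the position is nearly uncorrelated with $g$. By hypothesis it is also lucky with probability at least $\delta$, so the pieces rescue a fraction of the bad positions. In the remaining positions the coalition withdraws them by aborting, at almost no cost. This is the required progress.

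With an oracle, the hidden states are dependent. We restore independence by publishing all likely queries, following Impagliazzo and Rudich~\cite{IR89} and Barak and Mahmoody~\cite{BM09}. Our adversary also simulates futures that never take place, and we check with a second moment argument that this look-ahead does no harm.

\paragraph{Organization.}
Section~\ref{sec:prelim} describes the model and states Bourgain's theorem. Section~\ref{sec:rounds} derives the lower bound from the amplification lemma, which is proved in Section~\ref{sec:amp}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
Tapes, messages and states range over finite sets. We write $\log^* x$ for the number of times that $\log_2$ must be applied to $x$ to reach a value at most $1$. A \emph{$\beta$-random} subset contains each element independently with probability $\beta$. For a vector $w$, we write $w_B$ and $w_{-B}$ for its restrictions to $B$ and to the complement of $B$, and $w^{U\to v}$ for the result of overwriting the coordinates in $U$ with $v$.

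\subsection{Protocols and Adversaries}

The oracle $H$ is a uniformly random function between two finite sets. An \emph{$(n,R,Q)$-protocol} has $n$ parties with independent random tapes, and $R$ rounds. In each round, every active party makes at most $Q$ queries and broadcasts a message determined by its tape, the earlier transcript, and the answers. A party that aborts is inactive and silent from then on. The protocol is specified for every pattern of aborts, and its \emph{outcome} is a bit determined by the transcript.

The last assumption costs at most one round. If the parties compute their outputs privately, let them announce these and take the majority. When fewer than $n/3$ parties are corrupted and the honest parties agree, the majority is their common output.

\begin{definition}
A \emph{tape-and-abort adversary} first queries $H$ and chooses a coalition $B$, a target $b\in\zo$, and the tapes of the parties in $B$. In each round it sees the honest messages, may query $H$, and chooses which members of $B$ abort instead of sending their messages. The other members follow the protocol. The adversary \emph{wins} if the outcome is $b$.
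\end{definition}

As usual in this model, the adversary is charged only for its queries. The target must be allowed to depend on $H$, since otherwise a fixed bit of $H$ would count as a perfect coin.

\subsection{Influence in Product Spaces}

Let $w$ be a random point of a product space, and let $w^{(i)}$ be obtained by resampling coordinate $i$. For a $\zo$-valued function $g$, let $\Inf_i(g)=\Pr[g(w)\ne g(w^{(i)})]$ and $\Inf(g)=\sum_i\Inf_i(g)$.

Every real function $f$ is the sum of the orthogonal components
\begin{equation}\label{eq:es}
f^{=S}(w')=\sum_{U\subseteq S}(-1)^{|S\setminus U|}\,\E_w f\big(w^{U\to w'_U}\big).
\end{equation}
For $\zo$-valued $g$ we have $|g^{=S}|\le 2^{|S|}$ and $\sum_{S\ni i}\E[(g^{=S})^2]=\Inf_i(g)/2$.

\begin{theorem}[Bourgain~\cite{Bou99}; see Theorem 10.47 of~\cite{OD14}]\label{thm:bourgain}
For $K\ge1$ and $0<\gamma<1/2$, there are positive integers $k=O(K/\gamma^2)$ and $M=\exp(O(k^2))$ with the following property. If $g$ is $\zo$-valued and $\Inf(g)\le K$, then each point $w$ can be assigned a family $\cF_w$ of at most $M$ sets, each of size at most $k$, so that
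\[
\E_w\sum_{S\notin\cF_w}g^{=S}(w)^2\le\gamma^2 .
\]
\end{theorem}

The statement in~\cite{OD14} has identical factors. For the general case, replace every factor by the whole product, let coordinate $i$ read only its $i$-th component, and for each $w$ fix the unread components in the best way.

\section{A lower bound on the number of rounds}\label{sec:rounds}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that the following holds for all $0<\eps<1/2$ and $R,Q\ge1$. If $\log^* n\ge cR+\log^*(1/\eps)$, then every $(n,R,Q)$-protocol has a tape-and-abort adversary that corrupts at most $\eps n$ parties, makes at most $(nQ)^{2^{cR}}$ queries, and wins with probability at least $1-\eps$.
\end{theorem}

\begin{corollary}\label{cor:leader}
Under the same hypotheses, if a protocol with $R-1$ rounds elects a leader determined by the transcript, then such an adversary can make the leader corrupted with probability at least $1-2\eps$.
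\end{corollary}

\begin{proof}
Add a round in which the leader broadcasts a fresh random bit. This bit is the outcome, with default $0$. An honest leader misses the adversary's target with probability $1/2$.
\end{proof}

\begin{corollary}\label{cor:bb}
Fix $\eps$ and $R$, and let $n$ be as in Theorem~\ref{thm:main}. There is no fully black-box construction, from one-way functions, of an $R$-round protocol over a public broadcast channel in which every efficient adversary corrupting $\eps n$ parties wins with probability less than $1-2\eps$.
\end{corollary}

\begin{proof}
This is the standard argument of~\cite{IR89}. Instantiate the construction with a random function. For each security parameter, the adversary of Theorem~\ref{thm:main} makes polynomially many queries, and it wins with probability at least $1-2\eps$ for at least half of the functions. So for a set of functions of measure at least $1/2$, it does this for infinitely many parameters. The reduction, run with this adversary, then inverts those functions with non-negligible probability using polynomially many queries. Any such algorithm has negligible success for almost every function, a contradiction.
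\end{proof}

To prove Theorem~\ref{thm:main}, we need a notion of an intermediate stage of the protocol. A \emph{table} is a partial function from the domain of the oracle to its range. A \emph{state} of a party is a tape together with a table.

\begin{definition}
A \emph{position} $\pi$ before round $s$ consists of a transcript of the first $s-1$ rounds, a public table $P$, and a distribution $\mu_i$ on states for each active party $i$. The tables of these states have at most $(s-1)Q$ entries, all outside $\dom P$. The position is \emph{$\theta$-light} if, for each $i$, every point lies in the table of a $\mu_i$-random state with probability at most $\theta$.
\end{definition}

Given a function $G$, the \emph{game} $\Gamma(\pi,G)$ is played as follows. Draw states $\sigma_i\sim\mu_i$ independently. Form $H$ by overwriting $G$ with their tables, in a fixed order, and then with $P$. Run rounds $s,\dots,R$ with oracle $H$. An \emph{attacker} receives $\pi$, a set $B$ of active parties, their states $\sigma_B$, and a target $b$. It may query $H$, and it decides the aborts of $B$. We write $\val(\pi,B,\sigma_B,b;G)$ for its probability of winning, over $\sigma_{-B}$ and its own coins.

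\begin{lemma}\label{lem:ind}
Let $\alpha,\eta_0>0$ satisfy $3\alpha R\le1/4$ and $16^R\eta_0\le1/8$. For $1\le s\le R+1$, put
\[
\beta_s=1-(1-3\alpha)^{R+1-s},\qquad \eta_s=16^{R+1-s}\eta_0 .
\]
There is $\delta_s>0$, depending only on $\alpha,\eta_0$ and $R-s$, such that the following holds. For every $(n,R,Q)$-protocol and every $0<\gamma<1$, there are $\theta>0$ and an attacker $\cA_s$ making at most $N$ queries such that, for every $\theta$-light position $\pi$ before round $s$, with probability at least $1-\gamma$ over a uniform $G$,
\begin{equation}\label{eq:lucky}
\Pr_{B,\sigma_B}\Big[\max_b\val(\pi,B,\sigma_B,b;G)\ge1-\eta_s\Big]\ge\delta_s .
\end{equation}
Here $B$ is a $\beta_s$-random set of active parties. Moreover,
\[
\log^*\frac1{\delta_s}\le\log^*\frac1{\alpha\eta_0}+O(R+1-s)
\qquad\text{and}\qquad
N,\ \frac1\theta\le\Big(\frac{2^nQ}{\gamma\delta_s\alpha\eta_0}\Big)^{2^{O(R+1-s)}} .
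\]
\end{lemma}

We prove this lemma in Section~\ref{sec:ind}, after deriving the theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha=\eps/(12R)$, $\eta_0=\eps/(8\cdot16^R)$ and $\gamma=\eps/8$. Then $\beta_1\le\eps/4$ and $\eta_1=\eps/8$. Put $q=\lceil12\ln(2/\delta_1)/\eps\rceil$. For a large enough $c$, the hypothesis gives $n\ge2^q/(\gamma\delta_1\alpha\eta_0)$.

Split the parties into $q$ blocks of size at most $2n/q$, and regard each block as one party. This gives a $(q,R,nQ)$-protocol. Apply Lemma~\ref{lem:ind} to its initial position, in which all tables are empty. The game is then the protocol itself, with $H=G$. By the Chernoff bound, a $\beta_1$-random set contains more than $\eps q/2$ blocks with probability at most $\delta_1/2$. So for all but an $\eps/8$ fraction of oracles, with probability at least $\delta_1/2$ the pair $(B,\sigma_B)$ covers at most $\eps n$ parties and has value at least $1-\eps/8$ for some $b$.

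The adversary draws $O(\log(1/\eps)/\delta_1)$ such pairs and discards those that are too large. It estimates the value of each remaining pair for both targets to within $\eps/8$, by simulating the protocol with its own oracle. It then runs $\cA_1$ on the best choice. The search and the estimates each fail with probability at most $\eps/8$, and otherwise the chosen value is at least $1-3\eps/8$. So the adversary wins with probability at least $1-\eps$. The query bound follows from that of the lemma.
\end{proof}

\subsection{Proving the inductive lemma}\label{sec:ind}

The main ingredient is the following statement about one round, which involves no oracle. In it, $D$ is the set of parties that abort now, and $p_{D,B',b}$ is the probability that the coalition $B'$ goes on to obtain $b$.

\begin{lemma}[Amplification by aborts]\label{lem:amp}
Let $\sigma_1,\dots,\sigma_n$ be independent random variables, and let $x_i$ be a function of $\sigma_i$. For $D\subseteq[n]$, $B'\subseteq[n]\setminus D$ and $b\in\zo$, let $p_{D,B',b}$ be a $[0,1]$-valued function of $\sigma_{-D}$. For $B\subseteq[n]$, define
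\[
V_b(B)=\max_{D\subseteq B,\ B'\subseteq B\setminus D}\ \E\big[p_{D,B',b}\mid\sigma_B,x_{-B}\big].
\]
Let $0<\alpha\le1/12$, $0\le\beta'\le1/2$, $0<\eta\le1/16$ and $0<\delta\le1$. Suppose that for every $D$ and every value of $x_{-D}$, a $\beta'$-random subset $B'$ of $[n]\setminus D$ satisfies
\begin{equation}\label{eq:hyp}
\Pr_{B',\sigma_{B'}}\Big[\max_b\E\big[p_{D,B',b}\mid\sigma_{B'},x_{-D}\big]\ge1-\eta\ \Big|\ x_{-D}\Big]\ge\delta .
\end{equation}
Let $1-\beta=(1-3\alpha)(1-\beta')$. Then a $\beta$-random set $B$ satisfies
\[
\Pr_{B,\sigma_B}\Big[\max_b\E\big[V_b(B)\mid\sigma_B\big]\ge1-8\eta\Big]\ge\delta',
\]
where $\delta'$ depends only on $\alpha,\eta,\delta$, and $1/\delta'\le\exp\exp\exp\big((\alpha\eta\delta)^{-O(1)}\big)$.
\end{lemma}

We prove Lemma~\ref{lem:amp} in Section~\ref{sec:amp}.

\begin{proof}[Proof of Lemma~\ref{lem:ind}]
We use backward induction on $s$. For $s=R+1$ the outcome is already determined, so $\delta_{R+1}=1$ works with no queries. Assume the lemma for $s+1$.

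\paragraph{Parameters.}
Write $\eta=\eta_{s+1}$, and let $\delta'$ be given by Lemma~\ref{lem:amp} for $\alpha,\eta,\delta_{s+1}$. Let $L$ be the least integer with $(1-8\eta)^L\le\delta'/8$, and set
\[
\delta_s=\frac{\delta'}8(1-8\eta)^L\ge\frac{\delta'^2}{128},\qquad
\xi=\frac{c_0\gamma\delta_s^2}{L2^n},
\]
where $c_0$ is a small absolute constant. The induction hypothesis, with $\xi$ in place of $\gamma$, gives $\theta_{s+1}$ and an attacker $\cA_{s+1}$ making $N_{s+1}$ queries. Define, in this order,
\begin{gather*}
I=2Ln,\qquad \ell=\lceil n/\xi^3\rceil,\qquad N_0=2L\,3^n(\ell+1)(N_{s+1}+nRQ),\\
\theta'=\min\Big\{\theta_{s+1},\frac{\xi}{nN_0}\Big\},\qquad
N_2=\Big\lceil\frac{IRQ}{\theta'\xi}\Big\rceil,\qquad
\kappa=\frac{\xi\theta'}{2I\,(N_0+I(RQ+N_2))},\\
N_1=\Big\lceil\frac{nRQ}{\kappa\xi}\Big\rceil,\qquad \theta=\frac{\xi}{IN_1}.
\end{gather*}
Fix a $\theta$-light position $\pi$ before round $s$.

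\paragraph{Publishing the likely queries.}
Let $P'$ be a table extending $P$. In a \emph{fresh run} under $P'$, party $i$ draws a state from $\mu_i$ and computes its round-$s$ message $x_i$. A query is answered from the party's table if possible, and otherwise from $P'$ if possible. Any other query receives a uniformly random answer, which is added to the party's table. We use two lists of queries.
\begin{itemize}
\item \emph{Common queries.} Start with $P'=P$. As long as some point outside $\dom P'$ lies, with probability more than $\kappa$, in the table of some party after its fresh run under $P'$, query the first such point and add it to $P'$. Stop after $N_1$ queries.
\item \emph{Individual queries for party $i$.} Given the final $P'$ and $x_i$, start with an empty table $u_i$. As long as some point outside $\dom P'\cup\dom u_i$ lies in the table of party $i$ with probability more than $\theta'$, conditioned on $(x_i,u_i)$, query the first such point and add it to $u_i$. Stop after $N_2$ queries. The probabilities refer to the fresh run, continued so that these queries are answered and recorded like the party's own.
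\end{itemize}
A list \emph{overflows} if it reaches its limit. The \emph{extended message} of party $i$ is $\hat x_i=(x_i,u_i)$. Its \emph{extended state} $\hat\sigma_i$ consists of its tape, its final table, and $\hat x_i$.

\begin{claim}\label{clm:heavy}
If the common queries are answered by a uniform $G$, they overflow with probability at most $\xi$. In a fresh run, the individual queries overflow with probability at most $\xi/I$. If the common queries do not overflow, each point outside $\dom P'$ lies in the table of $\hat\sigma_i$ with probability at most $2\kappa/\theta'$.
\end{claim}

\begin{proof}
Let each party compute its message using $G$ overwritten by $P$ and by its own table. Conditioned on the common queries so far, this is a fresh run under the current $P'$. So each common query belongs, with conditional probability more than $\kappa$, to the set of at most $nRQ$ points that are in the initial tables or are queried by the parties. The expected number of common queries is therefore at most $nRQ/\kappa$. Likewise, the expected number of individual queries is at most $RQ/\theta'$. Markov's inequality gives the first two statements.

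A point outside $\dom P'$ is in the table before the individual queries with probability at most $\kappa$. When it becomes an individual query, it is in that table with conditional probability more than $\theta'$. So it becomes one with probability at most $\kappa/\theta'$.
\end{proof}

For a set $D$ of active parties and extended messages $\hat x_{-D}$, define a position $\pi_D$ before round $s+1$. The parties in $D$ abort, and the others send $x_i$. The public table $P_D$ is $P'$ together with the tables $u_i$ for $i\notin D$, with conflicts resolved in a fixed way. The state of party $i\notin D$ is that of a fresh run conditioned on $\hat x_i$, with its entries in $\dom P_D$ removed. If no individual list overflows, $\pi_D$ is $\theta'$-light.

\paragraph{The attacker.}
Using its oracle $H$, the attacker $\cA_s$ makes the common queries. After seeing the honest messages, it computes the extended messages of all active parties and the extended states of $B$. An \emph{option} is a pair $(D,B')$ with $D\subseteq B$ and $B'\subseteq B\setminus D$. For each option it simulates $\ell$ plays of $\Gamma(\pi_D,H)$ by $\cA_{s+1}$ with coalition $B'$ and target $b$. In these plays the parties in $B\setminus D$ have their actual extended states, and the honest states are drawn from $\pi_D$. It picks an option with the most wins, aborts $D$, and continues as $\cA_{s+1}$ on $(\pi_D,B',b)$. If it meets an extended message that is impossible in a fresh run, it gives up.

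It makes at most $N_0+N_1+nN_2$ queries. This number and $1/\theta$ are bounded by a fixed polynomial in $N_{s+1}$, $1/\theta_{s+1}$, $2^n$, $Q$, $R$, $L$ and $1/\xi$. The bounds on $N$ and $1/\theta$ follow by induction, and the bound on $\delta_s$ follows from Lemma~\ref{lem:amp}.

\paragraph{Analysis.}
We compare two experiments, each depending on $G$. In the \emph{real} experiment, draw $B$, $\sigma_B$ and a uniform bit $b$, and let $\cA_s$ play $\Gamma(\pi,G)$ independently $L$ times with these fixed. Let $r(G)=\E[\val^L]$ be the probability that it wins every time.

In the \emph{ideal} experiment, compute $P'$ from $G$, draw $B$ and $b$, and draw $\hat\sigma_B$ by fresh runs. Then repeat the following independently $L$ times. Draw $\hat\sigma_{-B}$ by fresh runs. Choose an option as $\cA_s$ does, but simulating $\Gamma(\pi_D,G)$. Finally, let $\cA_{s+1}$ play $\Gamma(\pi_D,G)$ with the states $\hat\sigma_{-D}$. Let $r^*(G)$ be the probability that all $L$ final plays are won.

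\begin{claim}\label{clm:ideal}
There is a function $\zeta(G)\ge0$ with $\E\zeta\le2^{n+2}\xi$ such that $r^*(G)\ge4\delta_s-L(\zeta(G)+3\xi)$.
\end{claim}

\begin{proof}
Fix $G$. The extended states of the fresh runs are independent. Let $p_{D,B',b}(\hat\sigma_{-D})$ be the probability that $\cA_{s+1}$, with coalition $B'$ and target $b$, wins $\Gamma(\pi_D,G)$ when the states are $\hat\sigma_{-D}$. Condition~\eqref{eq:hyp} for $(D,\hat x_{-D})$, with $\beta'=\beta_{s+1}$ and $\delta=\delta_{s+1}$, is exactly~\eqref{eq:lucky} for $\pi_D$. Call the pair $(D,\hat x_{-D})$ \emph{bad} if this condition fails, and let $\zeta(G)$ be the probability over $\hat x$ that some $D$ gives a bad pair.

Given $P'$ and $\hat x$, the function $G$ is uniform outside $\dom P'$, and $\Gamma(\pi_D,G)$ ignores $G$ on $\dom P'$. So the induction hypothesis and Claim~\ref{clm:heavy} give $\E\zeta\le2^n\xi+\xi$.

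Redefine $p_{D,B',b}$ to be $1$ on bad pairs, and apply Lemma~\ref{lem:amp}. For the redefined values, averaging over $B$, $\hat\sigma_B$ and $b$ gives
\[
\E\Big[\E\big[V_b(B)\mid\hat\sigma_B\big]^L\Big]\ge\frac{\delta'}2(1-8\eta)^L=4\delta_s .
\]
The redefinition changes $V_b(B)$ only when some pair is bad. By Hoeffding's inequality, all of the at most $3^n$ options are estimated to within $\xi$ except with probability $\xi$. So using the estimates loses at most $3\xi$ in each repetition. The claim follows, since $y\mapsto y^L$ is $L$-Lipschitz on $[0,1]$.
\end{proof}

\begin{claim}\label{clm:real}
We have $\E_G\big[(r(G)-r^*(G))^2\big]\le20\xi$.
\end{claim}

\begin{proof}
Run two independent ideal experiments with the same $G$. Together they draw at most $I$ extended states, which we call \emph{instances}. Imagine that the final play is carried out for every option. All plays together, simulated and final, make at most $N_0$ queries. A play \emph{uses} an instance if that instance's table is written into its oracle. We say that there is a \emph{collision} if one of the following happens.
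\begin{enumerate}
\item A list overflows, or a common query lies in the initial table of an instance.
\item The tables of two instances share a point outside $\dom P'$.
\item A play for an option $(D,B')$ queries a point outside $\dom P_D$ that lies in the table of an instance it does not use.
\end{enumerate}
The first event has probability at most $2\xi+IN_1\theta=3\xi$. In the absence of overflows, the second has probability at most $I^2(RQ+N_2)\cdot2\kappa/\theta'$ by Claim~\ref{clm:heavy}.

For the third, there are two kinds of unused instances. An instance that belongs to $D$, to another repetition, or to the other experiment is independent of the play given $G$. Each query hits it with probability at most $2\kappa/\theta'$. An honest instance of the same repetition affects a simulated play only through its extended message. Each query hits it with probability at most $\theta'$. So the third event contributes at most $N_0(2I\kappa/\theta'+n\theta')$. Altogether, a collision has probability at most $5\xi$.

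Now fix $j\in\{0,1,2\}$. Form $\tilde G$ from $G$ by writing in the random answers drawn by the instances of the first $j$ experiments. Until a collision occurs, this is lazy sampling of a uniform function: first at the common queries, then at the new queries of these instances, and then everywhere else. Without a collision, the two experiments proceed exactly as $j$ real experiments and $2-j$ ideal experiments on $\tilde G$. Indeed, the first two events ensure that the real attacker obtains the same $P'$ and the same extended states and messages. After that, the oracles of corresponding plays differ only on the tables of unused instances, and these points are not queried.

Hence each of $\E[(r^*)^2]$, $\E[rr^*]$ and $\E[r^2]$ is within $5\xi$ of the probability that both ideal experiments succeed. Expanding the square proves the claim.
\end{proof}

By the two claims and Markov's inequality, if $c_0$ is small enough then $r(G)\ge2\delta_s$ with probability at least $1-\gamma$. Also, $(1-16\eta)^L\le(1-8\eta)^{2L}\le\delta_s$. So for such $G$,
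\[
\Pr_{B,\sigma_B,b}\big[\val\ge1-16\eta\big]\ge r(G)-(1-16\eta)^L\ge\delta_s .
\]
Since $16\eta=\eta_s$, this gives~\eqref{eq:lucky}.
\end{proof}

\section{From a small chance to near certainty}\label{sec:amp}

This section proves Lemma~\ref{lem:amp}, and we keep its notation and hypotheses throughout. We first define a potential that measures the strength of a coalition. We then show that, when the potential grows slowly with the density of the coalition, it can be raised by corrupting a few more parties with suitable states. Finally, we show that a random coalition contains these parties and states with probability bounded away from zero.

\subsection{Profiles and their potential}

A \emph{profile} $w$ describes each party as \emph{silent} ($w_i=\bot$), as \emph{corrupt} with a given state $\sigma_i$, or as \emph{honest} with a given message $x_i$. Let $V_b(w)$ be the maximum of $\E[p_{D,B',b}\mid w]$ over all $D$ consisting of the silent parties and some corrupt ones, and all sets $B'$ of corrupt parties outside $D$. The conditioning is on the states of the corrupt parties and the messages of the honest ones. Thus $V_b(B)$ is the value of the profile in which $B$ is corrupt and everyone else is honest.

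Corrupting a party only adds options and information. So, for every profile,
\begin{align}
V_b(w^{i\to\bot})&\le V_b(w^{i\to\sigma_i})\quad\text{for every }\sigma_i,\label{eq:m1}\\
V_b(w^{i\to x_i})&\le\E\big[V_b(w^{i\to\sigma_i})\mid x_i\big].\label{eq:m2}
\end{align}

A \emph{frozen set} $z$ assigns states to some of the parties. Given $z$ and $t\in[0,\alpha]$, we draw a random profile $w$ as follows. The frozen parties are corrupt, with the states in $z$. Every other party is, independently, silent with probability $2\alpha-t$, \emph{extra} with probability $2t$, and \emph{ordinary} otherwise. Extra parties are corrupt. An ordinary party is corrupt with probability $\beta'$ and honest otherwise. States and messages have their original distributions. Define
\[
\Phi(z,t)=\E[V_0(w)+V_1(w)]\in[0,2].
\]
For a party $i$ that is not frozen, and a fresh $\sigma_i$ with message $x_i$, let
\[
a_i=\sum_b\E\big[V_b(w^{i\to\sigma_i})-V_b(w^{i\to x_i})\big],\qquad
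d_i=\sum_b\E\big[V_b(w^{i\to\sigma_i})-V_b(w^{i\to\bot})\big].
\]
Both are nonnegative by~\eqref{eq:m1} and~\eqref{eq:m2}. Put $\Delta_i=a_i+d_i$.

\begin{claim}\label{clm:delta}
The following hold, where $i$ ranges over the parties that are not frozen.
\begin{enumerate}
\item $\partial_t\Phi(z,t)\ge\frac12\sum_i\Delta_i$.
\item Freezing $i$ with a fresh state raises $\Phi$ by at least $\alpha\Delta_i$ in expectation.
\item $\sum_b\E|V_b(w)-V_b(w^{i\to\bot})|\le\Delta_i$.
\end{enumerate}
\end{claim}

\begin{proof}
Party $i$ is silent with probability $2\alpha-t\ge\alpha$, and honest with probability $(1-\beta')(1-2\alpha-t)\ge\alpha$. This gives the second item. Differentiating these probabilities gives $\partial_t\Phi=\sum_i(d_i+(1-\beta')a_i)$, and hence the first.

For the third, condition on the type of party $i$. If it is corrupt, the sum equals $d_i$. If it is honest, then $\E[V_b(w^{i\to\sigma_i})\mid x_i]$ is at least both $V_b(w^{i\to x_i})$ and $V_b(w^{i\to\bot})$, so the sum is at most $a_i+d_i$.
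\end{proof}

\subsection{Making progress when the influence is small}

Set $K=8/\alpha$. A \emph{population} is an independent copy of $(\sigma_1,\dots,\sigma_n)$.

\begin{lemma}\label{lem:progress}
There are integers $m,r$ and a number $\lambda>0$, depending only on $\alpha,\eta,\delta$, with $m,r,1/\lambda\le\exp\exp((\alpha\eta\delta)^{-O(1)})$, such that the following holds. Suppose that $\partial_t\Phi(z,t)\le K$, and that $\E V_b(w)<1-4\eta$ for both $b$. Then there is a random extension $z'$ of $z$ by at most $r$ parties, whose new states are taken from $m$ fresh populations, such that $\E\Phi(z',t)\ge\Phi(z,t)+\lambda$.
\end{lemma}

The proof uses the following consequence of Bourgain's theorem.

\begin{lemma}\label{lem:cov}
Let $g$ be a $\zo$-valued function on a product space with $\Inf(g)\le K_0$. Let $k,M$ be given by Theorem~\ref{thm:bourgain} for $K_0$ and $\gamma$, and let $W=4^kM$. From a random point $w'$ one can sample a set $U$ with $|U|\le k$ and a weight $\omega\in[-W,W]$ with the following properties.
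\begin{enumerate}
\item For every $[0,1]$-valued $f$ and an independent point $w$,
\[
\big|\Cov(g,f)-\E\big[\omega\, f(w^{U\to w'_U})\big]\big|\le\gamma .
\]
\item $\E\omega=0$.
\item $\Pr[i\in U]\le\sqrt{\Inf_i(g)}$ for every $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $S\ne\emptyset$, let $h_S(w')=g^{=S}(w')\one[S\in\cF_{w'}]$. Choose each pair $U\subseteq S$ with probability $|h_S(w')|/W$, and set $\omega=(-1)^{|S\setminus U|}\operatorname{sign}(h_S(w'))\,W$. These probabilities sum to at most $M2^k2^k/W=1$. With the remaining probability, take $U=\emptyset$ and $\omega=0$.

By~\eqref{eq:es}, we have $\E[\omega f(w^{U\to w'_U})]=\sum_{S\ne\emptyset}\E[h_Sf^{=S}]$. Taking $f=1$ gives the second item. Since $\Cov(g,f)=\sum_{S\ne\emptyset}\E[g^{=S}f^{=S}]$, the first item follows from Cauchy--Schwarz and Theorem~\ref{thm:bourgain}. Finally, by Cauchy--Schwarz again,
\[
\Pr[i\in U]\le\frac{2^k}W\,\E\sum_{S\ni i}|h_S|\le\frac{2^k}W\sqrt{M\Inf_i(g)}\le\sqrt{\Inf_i(g)} .\qedhere
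\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:progress}]
Let $\gamma=\eta\delta/12$ and $K_0=12K/\eta$, and take $k,W$ from Lemma~\ref{lem:cov}. Put $W'=2^{k+1}W$, $m=\lceil(W'/\gamma)^2\rceil$ and $r=km$. Let $\tau$ be the largest number with
\begin{equation}\label{eq:tau}
W'(m+1)^2k\,\big(8\sqrt\tau/\eta\big)^{1/2}\le\gamma
\qquad\text{and}\qquad r\alpha^{-r}\tau\le\eta^2\delta/4 .
\end{equation}
Set $\lambda=\alpha\tau$. If some $\Delta_i\ge\tau$, then Claim~\ref{clm:delta} already gives the lemma. So assume that $\Delta_i<\tau$ for all $i$. Claim~\ref{clm:delta} also gives $\sum_i\Delta_i\le2K$.

\paragraph{The bad events.}
Fix $b$, choose a level $h$ uniformly in $[1-3\eta,1-2\eta]$, and let $g=\one[V_b<h]$, viewed as a function of the coordinates that are not frozen. By Claim~\ref{clm:delta}, $\E|V_b(w)-V_b(w^{(i)})|\le2\Delta_i$. So on average over $h$, we have $\Inf(g)\le4K/\eta$ and $\Pr[|V_b-h|\le\sqrt\tau]\le2\sqrt\tau/\eta$. Fix an $h$ for which neither quantity exceeds three times this bound, and call the resulting function $g_b$. Then $\Inf(g_b)\le K_0$, and for every $i$,
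\[
\Inf_i(g_b)\le\Pr\big[|V_b-h|\le\sqrt\tau\big]+\Pr\big[|V_b(w)-V_b(w^{(i)})|>\sqrt\tau\big]\le8\sqrt\tau/\eta .
\]
Moreover $\E g_b\ge\eta$, since otherwise $\E V_b\ge(1-\eta)(1-3\eta)\ge1-4\eta$.

\paragraph{The pieces.}
A \emph{piece} is a partial profile sampled as follows. Draw a fresh population $\sigma'$, and a random profile $w'$ whose states and messages outside $z$ come from $\sigma'$. Choose a uniform bit $b'$, and sample $(U,\omega)$ from $w'$ by Lemma~\ref{lem:cov} for $g_{b'}$. Start from $w'_U$, and \emph{refresh} it: independently for each honest entry $i$, with probability $\beta'$ make $i$ corrupt with state $\sigma'_i$.

For a piece $u$ with $j$ honest entries before the refresh, define
\[
\omega_b(u)=2\omega\,(1-\beta')^{-j}\,\one[b'=b\text{ and the refresh changed nothing}] .
\]
Then $|\omega_b|\le W'$. The factors in this definition undo the choice of $b'$ and the refresh. So the first two items of Lemma~\ref{lem:cov} hold for $g_b$ with the piece $u$ and the weight $\omega_b(u)$.

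Let $\cP=(u_1,\dots,u_m)$ be independent pieces, and let $w^{\cP}$ be $w$ overwritten by them in order. Let $\varphi_b(w)=\one[V_b(w)\ge1-\eta]$.

\begin{claim}\label{clm:luck}
We have $\E[\varphi_0(w^\cP)+\varphi_1(w^\cP)]\ge\delta$.
\end{claim}

\begin{proof}
Call a party \emph{clean} if it is ordinary in $w$ and is not overwritten, or if its entry in $w^\cP$ comes from an entry of a piece that was honest before the refresh. Let $D$ be the set of all other parties. Each of them is silent or corrupt in $w^\cP$. Condition on $D$ and on the messages of the clean parties. The corrupt clean parties then form a $\beta'$-random subset $B'$ of $[n]\setminus D$, and their states are distributed according to their messages. The pair $(D,B')$ is allowed in the definition of $V_b(w^\cP)$, so the claim follows from~\eqref{eq:hyp}.
\end{proof}

\begin{claim}\label{clm:decor}
For each $b$, we have $\E_\cP\Cov_w\big(g_b(w),\varphi_b(w^\cP)\big)\ge-3\gamma$.
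\end{claim}

\begin{proof}
Let $u_0$ be one more independent piece. If $u_0,\dots,u_m$ have pairwise disjoint domains, let $\psi(u_0,\dots,u_m)$ be the expectation of $\varphi_b$ at $w$ overwritten by all of them. Otherwise let $\psi=0$. The function $\psi$ is symmetric and takes values in $[0,1]$.

By the third item of Lemma~\ref{lem:cov}, some two domains meet with probability at most $(m+1)^2k(8\sqrt\tau/\eta)^{1/2}\le\gamma/W'$. Apply the first item to $f(w)=\varphi_b(w^\cP)$ and average over $\cP$. This shows that the expected covariance is within $2\gamma$ of $\E[\omega_b(u_0)\psi]$. The weights $\omega_b(u_j)$ are independent and have mean zero, so by symmetry,
\[
\big|\E[\omega_b(u_0)\psi]\big|=\Big|\E\Big[\psi\cdot\frac1{m+1}\sum_{j=0}^m\omega_b(u_j)\Big]\Big|\le\frac{W'}{\sqrt{m+1}}\le\gamma .\qedhere
\]
\end{proof}

\paragraph{The gain.}
Since $\E g_b\ge\eta$, the two claims give
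\begin{equation}\label{eq:rescue}
\sum_b\E\big[g_b(w)\varphi_b(w^\cP)\big]\ge\eta\delta-6\gamma=\eta\delta/2 .
\end{equation}
Let $Y$ be the union of the domains of the pieces, so $|Y|\le r$. Form $z'$ by freezing each $i\in Y$ with its state in the population of the last piece that contains $i$. The states behind the honest entries of $\cP$ have not been examined. So~\eqref{eq:m1} and~\eqref{eq:m2} give
\[
\E\Phi(z',t)\ge\sum_b\E\max\big\{V_b(w^{Y\to\bot}),\,V_b(w^\cP)\big\}.
\]

We next replace $w^{Y\to\bot}$ by $w$. The set $Y$ is independent of $w$. Silence its members one at a time. Every party that is not frozen is silent with probability at least $\alpha$, so each intermediate profile has density at most $\alpha^{-r}$ with respect to the law of $w$. By Claim~\ref{clm:delta} and~\eqref{eq:tau},
\[
\sum_b\E\big|V_b(w)-V_b(w^{Y\to\bot})\big|\le r\alpha^{-r}\tau\le\eta^2\delta/4 .
\]
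Finally, $V_b(w^\cP)\ge V_b(w)+\eta$ whenever $g_b(w)\varphi_b(w^\cP)=1$. Together with~\eqref{eq:rescue}, this yields
\[
\E\Phi(z',t)\ge\Phi(z,t)+\eta^2\delta/2-\eta^2\delta/4\ge\Phi(z,t)+\lambda .\qedhere
\]
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Lemma~\ref{lem:amp}]
Let $J=\lceil8/\lambda\rceil$. Start with $z$ empty and $t=0$, and repeat the following steps.
\begin{itemize}
\item Increase $t$, if necessary, until $\partial_t\Phi(z,t)\le K$. If this does not happen by $t=\alpha$, stop and fail.
\item If $\E V_b(w)\ge1-4\eta$ for some $b$, stop and succeed.
\item Otherwise, extend $z$ by Lemma~\ref{lem:progress}. If this was the $J$-th extension, stop and fail.
\end{itemize}
While $t$ increases, $\Phi$ grows at rate at least $K$, and each extension raises it by at least $\lambda$ in expectation. As $0\le\Phi\le2$, the final value of $t$ and the number $X$ of extensions satisfy $K\E t+\lambda\E X\le2$. So each kind of failure has probability at most $1/4$, and the process succeeds with probability at least $1/2$.

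The process uses at most $mJ$ populations $\sigma^1,\dots,\sigma^{mJ}$. It freezes a set $F$ of at most $rJ$ parties, and each $i\in F$ has the state $\sigma_i^{j(i)}$ for some index $j(i)$.

We now generate a random coalition together with the states of all parties. Let $\sigma^0$ be one more population. Independently for each $i$, draw $y_i$ uniformly from $[0,1]$, an index $j_i$ uniformly from $[mJ]$, and a bit $c_i$ that is $1$ with probability $\beta'$. Set
\[
B=\{i:y_i<3\alpha\text{ or }c_i=1\},\qquad
\sigma_i=\begin{cases}\sigma_i^{j_i}&\text{if }y_i<\alpha,\\ \sigma_i^0&\text{otherwise.}\end{cases}
\]
Then $B$ is $\beta$-random, and $\sigma$ is independent of $B$ and has the original distribution. Let $\cE$ be the event that the process succeeds, and that $y_i<\alpha$ and $j_i=j(i)$ for all $i\in F$. We have
\[
\Pr[\cE]\ge\frac12\Big(\frac\alpha{mJ}\Big)^{rJ}.
\]

Condition on the whole run of the process, which fixes $z$, $t$ and $b$, and on $\cE$. The parties in $F$ then belong to $B$ and have their frozen states. Declare a party $i\notin F$ silent if $y_i<2\alpha-t$, and extra if $2\alpha-t\le y_i<2\alpha+t$. Otherwise declare it ordinary, and corrupt exactly when $c_i=1$. Every party outside $F$ that is not silent takes its state from $\sigma^0$, which the process has not seen. So we obtain exactly the random profile $w$ for $(z,t)$. All of its silent and corrupt parties lie in $B$. By~\eqref{eq:m1} and~\eqref{eq:m2}, the conditional expectation of $V_b(B)$ is at least $\E V_b(w)\ge1-4\eta$.

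Let $Z=\max_b\E[V_b(B)\mid\sigma_B]$, a function of $(B,\sigma_B)$. The states outside $B$ come from $\sigma^0$, so given $(B,\sigma_B)$ they are independent of the process and of $\cE$. Hence $\E[Z\mid\cE]\ge1-4\eta$. By Markov's inequality, $\Pr[Z\ge1-8\eta\mid\cE]\ge1/2$. The lemma follows with $\delta'=\frac14(\alpha/(mJ))^{rJ}$.
\end{proof}

\subsection*{Conclusion}

We have not optimized the constant in Theorem~\ref{thm:main}, and we do not know whether a random oracle can save a constant factor over the $\log^* n+O(1)$ rounds of~\cite{RZ01,Fei99}. Our separation is also only a black-box one. It is natural to ask whether every constant-round protocol over a public channel that tolerates a linear coalition implies key agreement.

Theorem~\ref{thm:main} applies to the common coins used in constant-round Byzantine agreement, when these are generated over public channels without setup. It does not give a lower bound for agreement itself, where the adversary has to prevent a decision rather than force one. Random aborts were used in~\cite{CHMOS19} to bound the probability of agreement within two rounds, and it would be interesting to extend our argument to that problem.

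\begin{thebibliography}{CHMOS19}
\small
\bibitem[BL85]{BL85} M.~Ben-Or and N.~Linial. Collective coin flipping, robust voting schemes and minima of Banzhaf values. FOCS 1985.
\bibitem[BM09]{BM09} B.~Barak and M.~Mahmoody-Ghidary. Merkle puzzles are optimal. CRYPTO 2009.
\bibitem[Bou99]{Bou99} J.~Bourgain. Appendix to E.~Friedgut, Sharp thresholds of graph properties, and the $k$-SAT problem. \emph{J. Amer. Math. Soc.}, 1999.
\bibitem[CCWS21]{CCWS21} K.-M.~Chung, T-H.~H.~Chan, T.~Wen, and E.~Shi. Game-theoretic fairness meets multi-party protocols: The case of leader election. CRYPTO 2021.
\bibitem[CG26]{CG26} E.~Chattopadhyay and M.~Gurumukhani. A resolution of Friedgut's conjecture on influential coalitions. arXiv:2609.16401, 2026.
\bibitem[CGMA85]{CGMA85} B.~Chor, S.~Goldwasser, S.~Micali, and B.~Awerbuch. Verifiable secret sharing and achieving simultaneity in the presence of faults. FOCS 1985.
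\bibitem[CGRS25]{CGRS25} E.~Chattopadhyay, M.~Gurumukhani, N.~Ringach, and R.~A.~Servedio. Improved bounds for coin flipping, leader election, and random selection. arXiv:2504.01856.
\bibitem[CHMOS19]{CHMOS19} R.~Cohen, I.~Haitner, N.~Makriyannis, M.~Orland, and A.~Samorodnitsky. On the round complexity of randomized Byzantine agreement. arXiv:1907.11329.
\bibitem[Cle86]{Cle86} R.~Cleve. Limits on the security of coin flips when half the processors are faulty. STOC 1986.
\bibitem[CMB23]{CMB23} K.~Choi, A.~Manoj, and J.~Bonneau. SoK: Distributed randomness beacons. IACR ePrint 2023/728.
\bibitem[DLMM11]{DLMM11} D.~Dachman-Soled, Y.~Lindell, M.~Mahmoody, and T.~Malkin. On the black-box complexity of optimally-fair coin tossing. TCC 2011.
\bibitem[Fei99]{Fei99} U.~Feige. Noncryptographic selection protocols. FOCS 1999.
\bibitem[Fri04]{Fri04} E.~Friedgut. Influences in product spaces: KKL and BKKKL revisited. \emph{Combin. Probab. Comput.}, 2004.
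\bibitem[Fri26]{Fri26} E.~Friedgut. Small influential coalitions in $[0,1]^n$ via the junta theorem. arXiv:2610.03086, 2026.
\bibitem[IR89]{IR89} R.~Impagliazzo and S.~Rudich. Limits on the provable consequences of one-way permutations. STOC 1989.
\bibitem[KKL88]{KKL88} J.~Kahn, G.~Kalai, and N.~Linial. The influence of variables on Boolean functions. FOCS 1988.
\bibitem[KKZ24]{KKZ24} O.~Klein, I.~Komargodski, and C.~Zhu. On the (im)possibility of game-theoretically fair leader election protocols. IACR ePrint 2024/1961.
\bibitem[MW20]{MW20} H.~K.~Maji and M.~Wang. Black-box use of one-way functions is useless for optimal fair coin-tossing. CRYPTO 2020.
\bibitem[OD14]{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem[RB89]{RB89} T.~Rabin and M.~Ben-Or. Verifiable secret sharing and multiparty protocols with honest majority. STOC 1989.
\bibitem[RSZ02]{RSZ02} A.~Russell, M.~Saks, and D.~Zuckerman. Lower bounds for leader election and collective coin-flipping in the perfect information model. \emph{SIAM J. Comput.}, 2002.
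\bibitem[RZ01]{RZ01} A.~Russell and D.~Zuckerman. Perfect information leader election in $\log^* n+O(1)$ rounds. \emph{J. Comput. System Sci.}, 2001.
\end{thebibliography}

\end{document}
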